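\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}\newcommand{\LE}{\mathcal{LE}}\newcommand{\HH}{\mathcal H}
\newcommand{\bs}{\mathbf s}\newcommand{\bi}{\mathbf i}
\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}\smallskip}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\newenvironment{claim}[1]{\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof.}\ }
\newcommand{\QED}{\hfill Q.E.D.\par\medskip}

\begin{document}

\title{On a class of type II$_1$ factors arising from linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a type II$_1$ factor, a Cartan subalgebra coming from a free ergodic action of a discrete linear group with finite amenable radical is unitarily conjugate to any Cartan subalgebra whose dynamics has a free, uniformly expanding quotient. No approximation property is assumed, so the result covers lattices of higher rank. It gives a class $\LE$ of factors for which the underlying equivalence relation, and thus its $\ell^2$-Betti numbers, are isomorphism invariants. The main examples are the property (T) factors $L(\Z^n\rtimes SL(n,\Z))$, $n\ge 3$. We show that they have trivial fundamental group and that their automorphisms preserve $L(\Z^n)$ up to unitary conjugacy. We also show that they determine the action of $SL(n,\Z)$ on $\T^n$, up to finite groups, among all free ergodic actions of such linear groups.
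\end{abstract}

\maketitle

\begin{center}\textbf{Contents}\end{center}
\begin{quote}
0. Introduction\\
1. Preliminaries\\
2. Groups with sparse generic products\\
3. Expanding subalgebras: definition and examples\\
4. More on expanding subalgebras\\
5. The intertwining theorem\\
6. The class $\LE$ and its Betti numbers
\end{quote}

\head{0. Introduction.}

In [Po06a], Popa showed that the Cartan subalgebra $L(\Z^2)$ of $L(\Z^2\rtimes SL(2,\Z))$ can be recognized from the factor alone. It is a rigid subalgebra, and the factor has property H relative to it. Any Cartan subalgebra with the first property is conjugate to any Cartan subalgebra with the second. The $\ell^2$-Betti numbers of Gaboriau [G02] thus became invariants of the factor, which gave the first II$_1$ factor with trivial fundamental group.

For $n\geq 3$ the subalgebra $L(\Z^n)\subset L(\Z^n\rtimes SL(n,\Z))$ is still rigid. But the whole factor now has property (T), and there is no deformation to set against this rigidity. In this paper we prove a conjugacy theorem in which the geometry of linear groups takes the place of property H.

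Let $\LL$ be the class of infinite discrete subgroups of the groups $GL(d,\R)$, $d\geq 2$, that have no infinite amenable normal subgroup. It contains all infinite Zariski dense discrete subgroups of semisimple real algebraic groups, and in particular $SL(n,\Z)$, $n\geq 2$. A probability measure preserving (pmp) action on a compact manifold is called \emph{expanding} if some symmetric random walk on the group increases the logarithm of all small distances, on average (see 3.1). The actions of Zariski dense subgroups of $SL(n,\Z)$ on $\T^n$ are of this kind. So are the actions of Zariski dense subgroups of a non-compact simple Lie group on its compact quotients. Our main result, Theorem 6.2, gives the following.

\medskip
\emph{Let $\Lambda\curvearrowright Z$ be a free ergodic pmp action of a countable group, having a free expanding quotient. Let $\Gamma\curvearrowright X$ be an arbitrary free ergodic pmp action of a group $\Gamma\in\LL$, and let $t>0$. Then every isomorphism of $L^\infty(Z)\rtimes\Lambda$ onto $(L^\infty(X)\rtimes\Gamma)^t$ carries $L^\infty(Z)$ onto a unitary conjugate of $L^\infty(X)^t$.}
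\medskip

We denote by $\LE$ the class of factors having a Cartan subalgebra of both kinds. This class is closed under amplifications and tensor products. For $M\in\LE$ the associated equivalence relation $\mathcal R_M$ depends only on $M$. Hence so do the numbers $\beta_k(\mathcal R_M)$, and the orbit equivalence rigidity theorems of Zimmer and Furman become theorems about factors. Every ergodic action of a discrete Zariski dense subgroup of a non-compact centerless simple Lie group has an extension whose crossed product is in $\LE$. An enlargement of this kind of the class of admissible groups was asked for in [Po06a, 8.13.3$^\circ$].

The main examples are the factors $M_n=L(\Z^n\rtimes SL(n,\Z))$, $n\ge3$. We prove that the fundamental group $\mathcal F(M_n)$ is trivial. We also prove that if $M_n$ is isomorphic to $L^\infty(X)\rtimes\Gamma$, for a free ergodic action of some $\Gamma\in\LL$, then this action is virtually conjugate to $SL(n,\Z)\curvearrowright\T^n$. The factors $L(\Z^{2n}\rtimes Sp(2n,\Z))$, $n\geq 2$, are property (T) factors in $\LE$ with a non-zero Betti number.

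Connes proved that ICC property (T) groups give factors with countable fundamental group [C80], and he asked for its computation [C94, Appendix V.B]; see also [Po07, Section 3]. The first examples where it is trivial were constructed in [CDHK24], and many more in [CIOS23]. The recent preprints [OAI26a,b] treat the group factors of lattices in semisimple groups with property (T), while Connes' rigidity conjecture for general property (T) groups has turned out to be false (see [Zh26]). These works do not apply to $\Z^n\rtimes SL(n,\Z)$, and to our knowledge $\mathcal F(M_n)$ had not been computed for any $n\geq3$.

As for Cartan subalgebras, the uniqueness theorems of [OP10a] and [PV14a,b] use weak amenability, which fails in higher rank (see [LdS11]). The results of [BIP21] apply to all lattices, but only to weakly compact Cartan subalgebras. They cover profinite actions, and not the actions on tori.

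The proof compares two estimates for one scalar. Let $B_0=L^\infty(Y)$ be the subalgebra given by the expanding quotient, and assume that it does not intertwine into $A=L^\infty(X)$. We first show that $B_0$ has positive dimension over $A$. Thus, a random word of length $m$ in $\Lambda$ cuts $Y$ into cells that are exponentially small conditionally on $A$.

We then approximate each letter of the word by an element with finite Fourier support in $\Gamma$. The errors accumulate, but by self-adjointness a correlation of size $e^{-\varepsilon m}$ survives, with $\varepsilon$ as small as we please. On the other hand, once a short random element of $\Gamma$ is inserted, multiplication in $\Gamma$ is almost injective on most of the Fourier supports involved. This bounds the same correlation by $e^{-cm}$, with $c$ independent of $\varepsilon$.

Several ingredients have precedents. The use of negative powers of the distance goes back to Eskin and Margulis [EM04]. Deducing positive dimension from expansion is a step in [BFLM11], in a different setting. Counting group elements near a flat is a standard device in work on property RD, as in [La00]. That a regular abelian subalgebra makes the generators of a factor look like sparse matrices is the idea behind [Vo96].

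We do not prove that the factors in $\LE$ have only one Cartan subalgebra. Our theorem says nothing about a Cartan subalgebra of neither kind. In particular it does not settle the problem, recorded in [Io18], of whether all free ergodic actions of $SL(n,\Z)$ give factors with a unique Cartan subalgebra.

Section 1 fixes notation and collects some tools. In Section 2 we isolate the property of the groups in $\LL$ that we need. Sections 3 and 4 introduce expanding subalgebras and prove the dimension estimate. Section 5 contains the proof of the main technical result. In Section 6 we define the class $\LE$ and give the applications.

\head{1. Preliminaries.}

\para{1.1. Fourier cut-offs.} Let $\Gamma\curvearrowright(X,\mu)$ be a pmp action of a countable group on a standard space. Put $A=L^\infty(X)$ and $N=A\rtimes\Gamma$, with trace $\tau$, canonical unitaries $u_g$ and $\sigma_g=\mathrm{Ad}\,u_g|_A$. Each $\xi\in L^2(N)$ has an expansion $\xi=\sum_g\xi_gu_g$, with $\xi_g\in L^2(A)$, and
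\[
E_A(\xi\xi^*)=\sum_g|\xi_g|^2,\qquad E_A(\xi^*\xi)=\sum_g\sigma_{g^{-1}}(|\xi_g|^2).
\]
For $E\subset\Gamma$ we write $\xi^E=\sum_{g\in E}\xi_gu_g$. These cut-offs will only be estimated in the norm $\|\ \|_2$. We denote by $N_0\subset N$ the dense $*$-subalgebra of elements with finite support.

\begin{claim}{Lemma.}
Let $E,F\subset\Gamma$, $g\in\Gamma$, $z\in N_0$ and $\xi\in L^2(N)$. Assume that each element of $\Gamma$ can be written in at most $D$ ways as $hgk$, with $h\in E\cap\operatorname{supp}z$ and $k\in F$. Then
\[
\|z^Eu_g\xi^F\|_2^2\le D\,\tau\big(E_A(z^*z)\,\sigma_g(E_A(\xi\xi^*))\big).
\]
\end{claim}

\pf Each Fourier coefficient of $z^Eu_g\xi^F$ is a sum of at most $D$ non-zero terms $z_h\sigma_{hg}(\xi_k)$. By the Cauchy--Schwarz inequality, the left side is at most $D\sum_{h,k}\tau(|z_h|^2\sigma_{hg}(|\xi_k|^2))$. This is the right side. \QED

\para{1.2. Intertwining.} Let $p\in N$ be a projection and $B_0\subset pNp$ a von Neumann subalgebra. As in [Po06b], we write $B_0\prec_NA$ if $L^2(N)p$ contains a non-zero Hilbert $A$-$B_0$ bimodule that is finitely generated over $A$.

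Assume that $N$ is a factor, that $A$ is Cartan, that $p\in A$, and that $B=B_0'\cap pNp$ is a Cartan subalgebra of $pNp$. If $B_0\prec_NA$, then $A\prec_NB$, by passing to relative commutants [Va08, Lemma 3.5]. Hence $B$ and $Ap$ are conjugate by a unitary of $pNp$ [Po06a, Theorem A.1].

\para{1.3. Powers of a self-adjoint contraction.} For $0<\theta<1/2$ put $h(\theta)=\theta\log(1/\theta)+2\theta$. Note that $h(\theta)\to0$ as $\theta\to0$.

\begin{claim}{Lemma.}
For each $n\geq1$ there is a real polynomial $\Phi(t)=\sum_{j=n}^{2n}c_jt^j$, with $\sum_j|c_j|\le e^{h(\theta)n}$, such that for any self-adjoint contraction $T$ on a Hilbert space and any vector $\xi$,
\[
\|\Phi(T)\|\le1,\qquad\|\Phi(T)\xi-\xi\|\le(2/\theta)\|T\xi-\xi\|.
\]
\end{claim}

\pf Take $\Phi(t)=\sum_{i\le\theta n}\binom ni(1-t^2)^it^{2(n-i)}$. For $|t|\le1$ this is the probability that a binomial variable with parameters $n$ and $1-t^2$ is at most $\theta n$. So $0\le\Phi\le1$. Markov's inequality gives $1-\Phi(t)\le(1-t^2)/\theta\le2(1-t)/\theta$. All exponents lie between $n$ and $2n$, and
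\[
\sum_j|c_j|\le\sum_{i\le\theta n}\binom ni2^i\le\theta^{-\theta n}(1+2\theta)^n\le e^{h(\theta)n}.
\]
\QED

\para{1.4. Random products of matrices.} A \emph{symmetric family} in a group is a family $(g_s)_{s\in S}$, where $S$ is a finite set with a fixed point free involution $s\mapsto\bar s$, and $g_{\bar s}=g_s^{-1}$. For $\bs\in S^n$ we put $g_\bs=g_{s_1}\cdots g_{s_n}$. The symbols $\Prob$ and $\E$ refer to the uniform measure on $S$ or $S^n$.

Let $V$ be a Euclidean space of dimension at least $2$. For $g\in GL(V)$ choose unit vectors $a_g,b_g$ with $gb_g=\|g\|a_g$. Then $\|gz\|\ge\|g\|\,|\langle z,b_g\rangle|$ for all $z\in V$. Consider a symmetric family that generates a strongly irreducible subgroup of $GL(V)$. We use two known facts.

\smallskip
(1.4.1) If the subgroup is unbounded and contained in $SL(V)$, there is an $n$ such that $\E\log\|g_\bs z\|\ge1$ for all unit vectors $z$, where $\bs\in S^n$. This is Furstenberg's theorem [F63]; see also [BQ16, Chapter 4].

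\smallskip
(1.4.2) If the subgroup is proximal, then for every small enough $\omega>0$ there are $c,C>0$ such that, for all $n$ and all unit vectors $z$,
\[
\Prob\big(\angle(\R g_\bs z,\R a_{g_\bs})>e^{-2\omega n}\big)\le Ce^{-cn},\qquad
\Prob\big(|\langle a_{g_\bs},z\rangle|<e^{-\omega n}\big)\le Ce^{-cn}.
\]
This is [BQ16, Proposition 14.3], combined with the simplicity of the top Lyapunov exponent.

\head{2. Groups with sparse generic products.}

\para{2.1. Definition.} A countable group $\Gamma$ has \emph{sparse generic products} if there exist a symmetric family $(g_s)_{s\in S}$ in $\Gamma$, constants $c>0$, $C\geq1$, and subsets $E_\bs,F_\bs\subset\Gamma$, for $\bs\in S^n$, $n\geq1$, satisfying the following conditions.

\smallskip
(2.1.1) For all $h\in\Gamma$ and $n\geq1$ we have $\Prob(h\notin E_\bs)\le Ce^{-cn}$ and $\Prob(h\notin F_\bs)\le Ce^{-cn}$.

\smallskip
(2.1.2) For each finite set $\Sigma\subset\Gamma$ containing $e$ there is a polynomial $\pi$ with the following property. For all $n,L\geq1$ and $\bs\in S^n$, each element of $\Gamma$ can be written in at most $C^n\pi(L)$ ways as $hg_\bs k$, with $h\in E_\bs\cap\Sigma^L$ and $k\in F_\bs$.

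\smallskip
It is important that $C$ does not depend on $\Sigma$, and that the size of $k$ is not restricted.

\para{2.2. Semisimple groups.} Let $G$ be the group of real points of a connected semisimple real algebraic group. We use the standard facts in [BQ16, Chapter 6]. Fix a Cartan decomposition $G=Ke^{\mathfrak a^+}K$ and an Iwasawa decomposition $G=e^{\mathfrak a}UK$. Let $U^-$ be the unipotent group opposite to $U$, and put $r=\dim\mathfrak a$. Let $o$ be the base point of the symmetric space $G/K$, and write $|g|=d(o,go)$.

For each simple restricted root $\alpha$ there is a proximal irreducible representation $(\rho_\alpha,V_\alpha)$ whose highest weight $\chi_\alpha$ is a multiple of the corresponding fundamental weight. We give $V_\alpha$ a $K$-invariant scalar product for which $\mathfrak a$ acts by symmetric operators, and we let $e_\alpha$ be a unit highest weight vector. Then $U$ fixes $e_\alpha$, and $\|\rho_\alpha(e^a)\|=e^{\chi_\alpha(a)}$ for $a\in\mathfrak a^+$. The lines $\R e_\alpha$ have a minimal parabolic subgroup as common stabilizer, and this subgroup meets $U^-$ trivially.

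\begin{claim}{Lemma.}
Let $\Gamma\subset G$ be discrete. There is a constant $C_0$ such that for all $t\in G$ and $R,\ell\ge1$, at most $e^{C_0R}\ell^{\,r}$ elements $h\in\Gamma$ satisfy $|h|\le\ell$ and
\[
\|\rho_\alpha(h)\|\,\|\rho_\alpha(h^{-1}t)\|\le e^R\|\rho_\alpha(t)\|\quad\text{for all }\alpha.\tag{2.2.1}
\]
\end{claim}

\pf Write $t=k_1e^ak_2$ with $a\in\mathfrak a^+$, and $k_1^{-1}h=e^buk$ with $b\in\mathfrak a$, $u\in U$, $k\in K$. Applying $\rho_\alpha(h^{-1}t)$ to the unit vector $\rho_\alpha(k_2^{-1})e_\alpha$ gives
\[
\|\rho_\alpha(h^{-1}t)\|\ge e^{\chi_\alpha(a)-\chi_\alpha(b)}.
\]
So (2.2.1) implies $\|\rho_\alpha(e^bu)\|\le e^{R+\chi_\alpha(b)}$. Applying the transpose of $\rho_\alpha(e^bu)$ to $e_\alpha$, we get $\|\rho_\alpha(u^*)e_\alpha\|\le e^R$ for all $\alpha$. Here $u^*\in U^-$ is the image of $u^{-1}$ under the Cartan involution.

The vector $(e_\alpha)_\alpha\in\bigoplus_\alpha V_\alpha$ has trivial stabilizer in the unipotent group $U^-$, and orbits of unipotent groups in affine space are Zariski closed. So the orbit map is a closed embedding. Thus the matrix entries of $u^*$, in a fixed faithful representation, are polynomials in the vectors $\rho_\alpha(u^*)e_\alpha$. It follows that $|u|\le C_1R$, for a constant $C_1$ depending only on $G$.

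Hence $ho$ is within distance $C_1R$ of the point $k_1e^bo$. This point lies in the ball of radius $\ell+C_1R$ about $o$ in the $r$-dimensional flat $k_1e^{\mathfrak a}o$, which depends only on $t$. That ball is covered by $O((\ell+R)^r)$ balls of radius one. Since $\Gamma$ is discrete, a volume comparison shows that a ball of radius $C_1R+1$ in $G/K$ contains $ho$ for at most $e^{O(R)}$ elements $h\in\Gamma$, whatever its center. \QED

\begin{claim}{2.3. Theorem.}
Every group in $\LL$ has sparse generic products.
\end{claim}

\pf Assume first that $\Gamma$ is discrete and Zariski dense in a group $G$ as in 2.2. Choose a symmetric family in $\Gamma$ generating a Zariski dense subgroup [Ti72]. This subgroup acts strongly irreducibly on each $V_\alpha$, and also proximally, since it contains loxodromic elements [BQ16, Chapter 6]. Choose $\omega$ so that (1.4.2) holds for all $\alpha$.

Let $g=g_\bs$, with $\bs\in S^n$. Omitting $\rho_\alpha$ from the notation, define
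\begin{align*}
E_\bs&=\{h\in\Gamma:\ |\langle a_g,b_h\rangle|\ge e^{-\omega n}\text{ in every }V_\alpha\},\\
F_\bs&=\{k\in\Gamma:\ \angle(\R ga_k,\R a_g)\le e^{-2\omega n}\text{ in every }V_\alpha\}.
\end{align*}
For the finitely many $n$ with $e^{\omega n}<2$ we take both sets empty instead. Then (2.1.1) follows from (1.4.2). If $h\in E_\bs$ and $k\in F_\bs$, then in every $V_\alpha$
\[
\|hgk\|\ge\|h\|\,\|k\|\,|\langle ga_k,b_h\rangle|\ge\|h\|\,\|k\|\,\|ga_k\|\,e^{-2\omega n}\ge e^{-C_2n}\|h\|\,\|gk\|,
\]
where $C_2\geq1$ depends only on the family and on $\omega$. So $t=hgk$ satisfies (2.2.1) with $R=C_2n$. Elements $h\in\Sigma^L$ satisfy $|h|\le L\max_{x\in\Sigma}|x|$, and $h$ and $t$ determine $k$. Lemma 2.2 now gives (2.1.2).

Now let $\Gamma\in\LL$ be arbitrary. Let $\mathbf H$ be the identity component of its Zariski closure, and $\Gamma_0=\Gamma\cap\mathbf H(\R)$. Let $q:\Gamma_0\to G$ be the map to the real points of the quotient of $\mathbf H$ by its radical. The kernel of $q$ is a solvable normal subgroup of $\Gamma$, so it is finite. The image is Zariski dense. By Auslander's theorem [Ra72, Theorem 8.24], the closure of the image has solvable identity component. The Lie algebra of this component is an ideal, by Zariski density, so it is zero. Thus $q(\Gamma_0)$ is discrete, and the first part applies to it.

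Lift the symmetric family to $\Gamma_0$. Fix representatives for $\Gamma/\Gamma_0$, and write $h=h_1h_0$ and $k=k_0k_1$, where $h_0,k_0\in\Gamma_0$ and $h_1,k_1$ are representatives. Declare that $h\in E_\bs$, respectively $k\in F_\bs$, when $q(h_0)$, respectively $q(k_0)$, lies in the corresponding set for $q(\Gamma_0)$. For $h\in\Sigma^L$, the element $h_0$ is a product of $L$ elements of a finite subset of $\Gamma_0$ depending only on $\Sigma$. So both conditions are preserved, with the count in (2.1.2) multiplied by at most $[\Gamma:\Gamma_0]^2|\ker q|$. \QED

\head{3. Expanding subalgebras: definition and examples.}

\para{3.1. Definitions.} Let $Y$ be a compact Riemannian manifold, with distance $d$, and let $\Lambda$ be a countable group acting on $Y$ by bi-Lipschitz homeomorphisms. The action is \emph{expanding} if there exist a symmetric family $(\lambda_i)_{i\in I}$ in $\Lambda$ and constants $c_0>0$, $0<r_0\le1$, such that the functions
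\[
\psi_i(y,y')=\log d(\lambda_iy,\lambda_iy')-\log d(y,y')
\]
satisfy
\[
\E\,\psi_i(y,y')\ge c_0\quad\text{whenever }0<d(y,y')\le r_0.\tag{3.1.1}
\]
We fix an integer $k\geq1$ with $|\psi_i|\le k$ for all $i$.

Let $M$ be a II$_1$ factor. An \emph{expanding subalgebra} of $M$ is a von Neumann subalgebra $B_0=L^\infty(Y,\nu)$, with $\nu$ a finite Borel measure, for which there is an expanding action $\Lambda\curvearrowright(Y,\nu)$ such that:

\smallskip
(3.1.2) for each $\lambda\in\Lambda$ there is a unitary $v_\lambda\in M$ with $v_\lambda bv_\lambda^*=b\circ\lambda^{-1}$, $b\in B_0$;

\smallskip
(3.1.3) $M$ is generated by $B_0'\cap M$ and the unitaries $v_\lambda$.

\smallskip
An element $\zeta\in M$ is \emph{homogeneous of degree} $\lambda$ if $\zeta b=(b\circ\lambda^{-1})\zeta$ for all $b\in B_0$. By (3.1.3), the homogeneous elements span a weakly dense $*$-subalgebra $M_0\subset M$.

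If $\Lambda\curvearrowright Z$ is a free ergodic pmp action with an expanding quotient $Y$, then $L^\infty(Y)$ is an expanding subalgebra of $L^\infty(Z)\rtimes\Lambda$. If the action on $Y$ is essentially free, the relative commutant of $L^\infty(Y)$ is $L^\infty(Z)$.

\para{3.2. Examples.} For an action by $C^1$ diffeomorphisms, (3.1.1) holds as soon as $\E\log\|D\lambda_i(z)\|\ge1$ for all unit tangent vectors $z$. This follows from the uniform continuity of the derivatives. By (1.4.1) we obtain the following examples.

$1^\circ$. Let $\Lambda\subset SL(d,\Z)$, $d\geq2$, be Zariski dense in a connected semisimple group acting irreducibly on $\R^d$. Then the action of $\Lambda$ on $\T^d$ dual to its action on $\Z^d$ is free, ergodic and expanding. Also, $\Lambda\in\LL$, by the Tits alternative [Ti72].

$2^\circ$. Let $H$ be a connected non-compact simple Lie group with trivial center, $\Delta\subset H$ a cocompact lattice, and $\Lambda\subset H$ a discrete Zariski dense subgroup. The derivative of the action $\Lambda\curvearrowright H/\Delta$ is the adjoint representation, so this action is expanding. It is essentially free, and it is mixing by the Howe--Moore theorem. Again $\Lambda\in\LL$.

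$3^\circ$. If $\Lambda_j\curvearrowright Y_j$, $j=1,2$, are expanding, then so is $\Lambda_1\times\Lambda_2\curvearrowright Y_1\times Y_2$. Indeed, take pairs of words of length $n$ as the symmetric family. By looking at the coordinate in which two nearby points are farther apart, one gets an average gain of at least $nc_0-\log2$, with $c_0$ the smaller of the two constants.

\begin{claim}{3.3. Lemma.}
For an expanding action there exist $0<\alpha\le1$ and $0<\rho<1$ with the following property. Let $y\ne y'$, and let $d_j$ be the distance between the images of $y$ and $y'$ after $j$ independent random steps $\lambda_i$. Then for all $m$,
\[
\Prob(d_0,\dots,d_m\le r_0)\le\rho^m\,d(y,y')^{-\alpha}.
\]
\end{claim}

\pf For $\alpha k\le1$ and $0<d(y,y')\le r_0$ we have $\E\,e^{-\alpha\psi_i}\le1-\alpha c_0+\alpha^2k^2$. Call the right side $\rho$; it lies in $(0,1)$ if $\alpha$ is small. Thus the expectation of $d_j^{-\alpha}1_{\{d_0,\dots,d_j\le r_0\}}$ is multiplied by at most $\rho$ at each step. Since $r_0\le1$, this variable is at least $1$ on the event considered. \QED

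\head{4. More on expanding subalgebras.}

Throughout this section, $N=A\rtimes\Gamma$ is as in 1.1 and is a II$_1$ factor. We let $p\in N$ be a non-zero projection, and $B_0=L^\infty(Y,\nu)$ an expanding subalgebra of $M=pNp$ with $B_0\not\prec_NA$. No assumption is made on $\Gamma$.

\para{4.1. The joint spectral measure.} The left action of $A$ and the right action of $B_0$ on $\HH=L^2(N)p$ define a projection valued measure on $X\times Y$. We identify a bounded Borel function $F$ on $X\times Y$ with the corresponding operator. For $\xi\in\HH$ we define the measure $\eta_\xi$ by $\int F\,d\eta_\xi=\langle F\xi,\xi\rangle$.

A \emph{reference measure} is a probability measure $\eta$ on $X\times Y$ that has the same null sets as the projection valued measure, and whose first marginal is $\mu$. Such measures exist because $A$ acts faithfully on $\HH$. Fix one, and disintegrate it as $\eta=\int\eta_x\,d\mu(x)$.

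Left multiplication by $u_g$ and right multiplication by $v_\lambda$ normalize the algebra of operators $F$. So $\eta$ is quasi-invariant under $\Gamma\times\Lambda$. Hence $\eta_{gx}$ and $\lambda_*\eta_x$ are equivalent to $\eta_x$, for almost all $x$. We write $F\circ g$ and $F\circ\lambda$ for the functions $F(gx,y)$ and $F(x,\lambda y)$.

Almost every $\eta_x$ is non-atomic. Otherwise there would be a Borel map $\varphi$, from a subset of $X$ to $Y$, whose graph has positive measure. A non-zero vector $\xi$ supported on this graph satisfies $\xi b=(b\circ\varphi)\xi$ for $b\in B_0$. Then $\overline{A\xi}$ would show that $B_0\prec_NA$. In particular, $B_0$ is diffuse.

\begin{claim}{4.2. Lemma.}
Let $(F_n)$ be a bounded sequence in $L^\infty(\eta)$ such that $F_n\circ g-F_n\to0$ in measure, for all $g\in\Gamma$.

$1^\circ$. For all $\lambda\in\Lambda$ we have $\int(F_n\circ\lambda-F_n)\,d\eta_p\to0$.

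$2^\circ$. If $\int|F_n|\,d\eta_p\to0$, then $F_n\to0$ in measure with respect to $\eta$.
\end{claim}

\pf We may assume $\|F_n\|\le1$. By hypothesis, the commutator of $F_n$ with left multiplication by any $z\in N_0$ tends strongly to $0$. Since $N_0p$ is dense in $\HH$, this gives $2^\circ$.

For $1^\circ$, put $v=v_{\lambda^{-1}}$ and note that $\int F_n\circ\lambda\,d\eta_p=\langle F_nv,v\rangle$. Choose $z\in N_0$ with $\|z\|\le1$ and $\|z-v\|_2\le\varepsilon$. Then $\|zp-v\|_2\le\varepsilon$ and $\|z^*zp-p\|_2\le2\varepsilon$. Also,
\[
\langle F_n(zp),zp\rangle-\langle F_np,z^*zp\rangle\to0.
\]
So $\limsup|\langle F_nv,v\rangle-\langle F_np,p\rangle|\le4\varepsilon$. \QED

For an integer $t$, let $B_t(y)$ be the closed ball of radius $e^{-t}$ about $y$, and put $m_t(x,y)=\eta_x(B_t(y))$.

\begin{claim}{4.3. Proposition.}
Let $\delta=c_0/(32k^2)$ and $\Omega_t=\{(x,y):m_t(x,y)\le e^{-\delta t}\}$. Then $\eta(\Omega_t)\to1$ as $t\to\infty$.
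\end{claim}

\pf We use the Besicovitch differentiation theorem on $Y$ [Fe69, 2.8--2.9] in the following form. Given two equivalent finite measures, at almost every $y$ the ratio of their masses on $B_t(y)$ has a finite positive limit. Moreover, their normalized restrictions to $B_t(y)$ approach each other in total variation.

Put $\Delta_t=\log(m_{t-k}/m_{t+k})\geq0$. Let $f_t^i(x,y)$ be the average of $\psi_i(y,\cdot)$ over $B_t(y)$ with respect to $\eta_x$. This is defined almost everywhere, because $\eta_x$ has no atoms. We have $|f^i_t|\le k$. By (3.1.1), $\E f_t^i\ge c_0$ for large $t$.

Differentiating $\eta_{gx}$ against $\eta_x$ shows that $f^i_t\circ g-f^i_t\to0$ almost everywhere. Next we differentiate $(\lambda_i)_*\eta_x$ against $\eta_x$ at the point $\lambda_iy$, and use the identity
\[
\psi_{\bar i}(\lambda_iy,\lambda_iy')=-\psi_i(y,y').
\]
Up to an error tending to $0$, it follows that $f_t^{\bar i}(x,\lambda_iy)$ is the $\eta_x$-average of $-\psi_i(y,\cdot)$ over $\lambda_i^{-1}B_t(\lambda_iy)$. This set and $B_t(y)$ both lie between $B_{t+k}(y)$ and $B_{t-k}(y)$. So the averages of $\psi_i(y,\cdot)$ over the two sets differ by at most $4k(1-e^{-\Delta_t})$. Thus
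\[
|f_t^i+f_t^{\bar i}\circ\lambda_i|\le4k\Delta_t+\varepsilon_t,\tag{4.3.1}
\]
where the functions $\varepsilon_t$ are uniformly bounded and tend to $0$ almost everywhere.

We also have $\sup_t\int e^{\Delta_t}d\eta<\infty$. To see this, partition $Y$ into Borel sets $Y_j$ of diameter less than $e^{-t-k}$, whose closed $e^{-t+k}$-neighborhoods $Y_j'$ overlap a bounded number of times, independently of $t$. For $y\in Y_j$ we have $e^{\Delta_t}\le\eta_x(Y_j')/\eta_x(Y_j)$. So $\int e^{\Delta_t}d\eta_x\le\sum_j\eta_x(Y_j')$, which is bounded.

Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\phi_n=\chi\Big(\frac{\log(1/m_n)}{\delta n}\Big).
\]
By differentiation, almost everywhere, $\log m_n\circ g-\log m_n$ is bounded in $n$ and $|\log m_n\circ\lambda_i-\log m_n|\le\Delta_n+O(1)$. Since $\Delta_n/n\to0$ in measure, both $\phi_n\circ g-\phi_n$ and $\phi_n\circ\lambda_i-\phi_n$ tend to $0$ in measure.

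Apply 4.2.1$^\circ$ to $F_n=\phi_nf^{\bar i}_{t}$, where $t=t(n)$ is any sequence of integers in $[n/2,n]$. Together with (4.3.1), this gives
\begin{align*}
2c_0\int\phi_n\,d\eta_p&\le\E\int\phi_n(f_t^i+f_t^{\bar i})\,d\eta_p\\
&=\E\int\phi_n(f_t^i+f_t^{\bar i}\circ\lambda_i)\,d\eta_p+o(1)\le4k\int\phi_n\Delta_t\,d\eta_p+o(1),
\end{align*}
uniformly for $n/2\le t\le n$. We sum over $n/2\le t\le n-k$. The sum of the $\Delta_t$ telescopes and is at most $2k\log(1/m_n)$. Where $\phi_n\neq0$, this is at most $4k\delta n$. Hence
\[
2c_0(n/2-k)\int\phi_n\,d\eta_p\le16k^2\delta n\int\phi_n\,d\eta_p+o(n).
\]
Since $16k^2\delta=c_0/2$, we get $\int\phi_n\,d\eta_p\to0$. By 4.2.2$^\circ$, $\phi_n\to0$ in measure. As $\phi_n=1$ outside $\Omega_n$, the proof is complete. \QED

\head{5. The intertwining theorem.}

\begin{claim}{5.1. Theorem.}
Let $\Gamma$ be a group with sparse generic products. Let $\Gamma\curvearrowright X$ be a pmp action such that $N=A\rtimes\Gamma$ is a type ${\rm II}_1$ factor, where $A=L^\infty(X)$. If $p\in N$ is a non-zero projection and $B_0$ is an expanding subalgebra of $M=pNp$, then $B_0\prec_NA$.
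\end{claim}

\pf Assume the contrary, so that Section 4 applies. The constants will be chosen in a definite order, and the order matters.

\medskip
\emph{Step 1. Constants that do not depend on any approximation.}
Let $(g_s)_{s\in S}$, $c$, $C$ be as in 2.1. Let $\alpha,\rho$ be as in 3.3, and $\delta$ as in 4.3. Define $\beta>0$ by $e^{\alpha\beta}=\rho^{-1/2}$, and put
\[
\gamma=\min\{\delta\beta,\ \tfrac12\log(1/\rho)\},\qquad\varepsilon=\tau(p)/8.
\]
Since $B_0$ is diffuse, there are finitely many partial isometries $w_l\in N$ with $w_1=p$, $w_l^*w_l\in B_0$ and $\sum_lw_lw_l^*=1$. The measure $\sum_l\eta_{w_l}$ has first marginal $\mu$. By averaging it with a reference measure, we obtain a reference measure $\eta$ with $\eta_{w_l}\le2\eta$ for all $l$.

\medskip
\emph{Step 2. Approximating $\Gamma$ by homogeneous elements.}
Choose $\theta_1$ with $h(\theta_1)\le c/8$. The span of the sets $w_lM_0w_{l'}^*$ is a weakly dense $*$-subalgebra of $N$. By Kaplansky's theorem it contains contractions $\tilde u_s$, $s\in S$, with
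\[
\tilde u_{\bar s}=\tilde u_s^*,\qquad\|\tilde u_s-u_{g_s}\|_2\le\theta_1\varepsilon/2.
\]
The formula $R\xi=\E\,u_{g_s}\xi\tilde u_s^*$ defines a self-adjoint contraction on $L^2(N)$, with $\|R1-1\|_2\le\theta_1\varepsilon/2$. Putting $\tilde u_\bs=\tilde u_{s_1}\cdots\tilde u_{s_n}$, we have
\[
R^n\xi=\E\,u_{g_\bs}\xi\tilde u_\bs^*.
\]

Write each $w_l^*\tilde u_sw_{l'}$ as a finite sum of homogeneous elements, and expand the products. We find $K\ge1$ such that, for all $n\geq 1$ and $\bs\in S^n$:

\smallskip
(5.1.1) Each $w_l^*\tilde u_\bs^*p$ is a finite sum of homogeneous elements $\zeta$. The sum of all the norms $\|\zeta\|$, over all $l$, is at most $K^n$. The inverses of their degrees shrink distances by a factor of at most $K^n$.

\smallskip
We fix these decompositions. Then we fix an integer $\kappa\geq1$ with
\[
K^3Ce^{-\gamma\kappa/4}\le e^{-c}.\tag{5.1.2}
\]

\medskip
\emph{Step 3. Approximating $\Lambda$ and $B_0$ by elements of finite support.}
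Choose $\theta_2$ with $\kappa h(\theta_2)\le c/8$. Let $v_i\in M$, $i\in I$, be unitaries implementing the $\lambda_i$, with $v_{\bar i}=v_i^*$. Let $\mathcal P$ be a finite Borel partition of $Y$ into sets of diameter at most $r_0$.

We approximate the $v_i$, in $\|\ \|_2$, by contractions $z_i\in N_0$ with $z_{\bar i}=z_i^*$. We also approximate the projections $1_P$, $P\in\mathcal P$, by self-adjoint elements $f_P\in N_0$ with $\sum_Pf_P^2\le1$. To obtain these, approximate each $\sum_P\epsilon_P1_P$, $\epsilon\in\{\pm1\}^{\mathcal P}$, by a self-adjoint contraction $z_\epsilon\in N_0$. Let $f_P$ be the average of $\epsilon_Pz_\epsilon$ over $\epsilon$. Bessel's inequality then gives $\sum_Pf_P^2\le1$.

The formulas
\[
T_0\xi=\sum_P1_P\,\xi f_P,\qquad T_1\xi=\E\,v_i^*\xi z_i,\qquad T=T_0T_1T_0
\]
define self-adjoint contractions on $L^2(N)$. We take the approximations so good that $\|Tp-p\|_2\le\theta_2\varepsilon/2$. Let $\Sigma\subset\Gamma$ be a finite set containing $e$ and the supports of all $z_i$ and $f_P$. Let $\pi$ be the polynomial given by (2.1.2), which we may take increasing on $[0,\infty)$.

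For $\bi\in I^m$ and $j=(P_1,P_1',\dots,P_m,P_m')\in\mathcal P^{2m}$, put $V_\bi=v_{i_1}\cdots v_{i_m}$ and
\[
z_{\bi,j}=(f_{P_1}z_{i_1}f_{P_1'})\cdots(f_{P_m}z_{i_m}f_{P_m'}).
\]
Define the set $C_{\bi,j}\subset Y$ by
\[
(1_{P_1}v_{i_1}1_{P_1'})\cdots(1_{P_m}v_{i_m}1_{P_m'})=V_\bi1_{C_{\bi,j}}.
\]
Explicitly, $C_{\bi,j}$ prescribes the cells of $\mathcal P$ visited by a point under the successive maps $\lambda_{i_m},\dots,\lambda_{i_1}$. For fixed $\bi$ these sets, some of them empty, partition $Y$. We have $\sum_jz_{\bi,j}^*z_{\bi,j}\le1$ and $\operatorname{supp}z_{\bi,j}\subset\Sigma^{3m}$. Also,
\[
T^mp=\E\,\Theta_\bi,\qquad\text{where}\quad\Theta_\bi=\sum_j1_{C_{\bi,j}}V_\bi^*z_{\bi,j}.
\]
By Lemma 3.3, for $y\neq y'$,
\[
\Prob(y,y'\text{ lie in the same }C_{\bi,j})\le\rho^md(y,y')^{-\alpha}.\tag{5.1.3}
\]

\medskip
\emph{Step 4. The lower bound.}
Let $n_0$ be a large integer, and $t=\lfloor\beta\kappa n_0\rfloor$. In what follows, the implied constants do not depend on $n_0$. Put
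\[
\xi_l=1_{\Omega_t}w_l\in\HH,\qquad\xi=\sum_l\xi_lw_l^*\in L^2(N).
\]
Then $\|\xi\|_2^2\le\sum_l\|\xi_l\|_2^2\le1$. By Proposition 4.3, $\|\xi-1\|_2\le\varepsilon$ if $n_0$ is large.

Let $\Phi_1$ and $\Phi_2$ be the polynomials of Lemma 1.3 for $(\theta_1,n_0)$ and $(\theta_2,\kappa n_0)$. Then $\|\Phi_1(R)\xi-1\|_2\le2\varepsilon$ and $\|\Phi_2(T)p-p\|_2\le\varepsilon$. Hence
\[
|\tau(\Phi_2(T)p\cdot\Phi_1(R)\xi)|\ge\tau(p)-3\varepsilon\geq\tau(p)/2.
\]
By the bound on the coefficients, there exist $n\in[n_0,2n_0]$ and $m\in[\kappa n_0,2\kappa n_0]$ such that
\[
J=\tau(T^mp\cdot R^n\xi)=\E\,\tau(\Theta_\bi u_{g_\bs}\xi\tilde u_\bs^*)\quad\text{satisfies}\quad|J|\ge\tfrac12\tau(p)e^{-cn_0/4}.\tag{5.1.4}
\]
Here $\bi\in I^m$ and $\bs\in S^n$ are independent.

\medskip
\emph{Step 5. Cutting the Fourier supports.}
Choose a finite partition of $p$ into projections $q\in B_0$ that refines all the partitions $(\lambda C_{\bi,j})_j$. Here $\bi$ runs over $I^m$, and $\lambda$ runs over the finitely many degrees occurring in (5.1.1) for words of length $n$. This partition does not depend on $\bs$. Put
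\[
\Theta_{\bi,\bs}=\sum_j1_{C_{\bi,j}}V_\bi^*z_{\bi,j}^{E_\bs},\qquad
\xi_{l,\bs}=\sum_q(\xi_lq)^{F_\bs}q,\qquad\xi_\bs=\sum_l\xi_{l,\bs}w_l^*.
\]
By orthogonality, $\|\Theta_{\bi,\bs}\|_2\le1$ and
\[
\|\Theta_\bi-\Theta_{\bi,\bs}\|_2^2\le\sum_j\|z_{\bi,j}^{\Gamma\setminus E_\bs}\|_2^2,\qquad
\|\xi-\xi_\bs\|_2^2\le\sum_{l,q}\|(\xi_lq)^{\Gamma\setminus F_\bs}\|_2^2.
\]
Both $\sum_j\|z_{\bi,j}\|_2^2$ and $\sum_{l,q}\|\xi_lq\|_2^2$ are at most $1$. So by (2.1.1), each right side has average over $\bs$ at most $Ce^{-cn}$.

Since $u_{g_\bs}$ and $\tilde u_\bs$ are contractions, $\tau(\Theta u_{g_\bs}\xi\tilde u_\bs^*)$ is a bilinear form of norm at most $1$ in $(\Theta,\xi)\in L^2(N)\times L^2(N)$. Therefore
\[
|J-J'|\le2C^{1/2}e^{-cn_0/2},\qquad\text{where}\quad J'=\E\,\tau(\Theta_{\bi,\bs}u_{g_\bs}\xi_\bs\tilde u_\bs^*).\tag{5.1.5}
\]

\medskip
\emph{Step 6. The upper bound.}
Fix $\bs$ and write $g=g_\bs$, $E=E_\bs$, $F=F_\bs$. Since $\Theta_{\bi,\bs}=p\Theta_{\bi,\bs}$, (5.1.1) expresses $\tau(\Theta_{\bi,\bs}u_g\xi_\bs\tilde u_\bs^*)$ as a sum of terms
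\[
J_{\bi,\zeta}=\tau(\Theta_{\bi,\bs}\,u_g\,\xi_{l,\bs}\,\zeta).
\]
Fix one of them, with $\zeta$ homogeneous of degree $\lambda$. Using $\zeta1_{C_{\bi,j}}=1_{\lambda C_{\bi,j}}\zeta$ and the trace property, we get
\[
J_{\bi,\zeta}=\sum_j\ \sum_{q\le1_{\lambda C_{\bi,j}}}\tau\big(z_{\bi,j}^E\,u_g\,(\xi_lq)^F\cdot q\zeta V_\bi^*\big).
\]
We have $\sum_q\|q\zeta V_\bi^*\|_2^2\le\|\zeta\|^2$. Apply the Cauchy--Schwarz inequality, and then Lemma 1.1 with $D=C^n\pi(3m)$. Since $\sum_jE_A(z_{\bi,j}^*z_{\bi,j})\le1$, this gives
\begin{align*}
|J_{\bi,\zeta}|^2&\le\|\zeta\|^2D\sum_j\tau\big(E_A(z_{\bi,j}^*z_{\bi,j})\,\sigma_g(E_A(\xi_l1_{\lambda C_{\bi,j}}\xi_l^*))\big)\\
&\le\|\zeta\|^2D\int_X\max_jE_A(\xi_l1_{\lambda C_{\bi,j}}\xi_l^*)\,d\mu.
\end{align*}

Let $\Omega_t^x\subset Y$ be the fiber of $\Omega_t$ over $x$. Since $\eta_{\xi_l}\le2\cdot1_{\Omega_t}\eta$, the integrand at $x$ is at most $2Q_\bi(x)^{1/2}$, where
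\[
Q_\bi(x)=\sum_j\eta_x(\lambda C_{\bi,j}\cap\Omega_t^x)^2.
\]
The average of $Q_\bi(x)$ over $\bi$ is an integral over pairs $y,y'\in\Omega_t^x$, with respect to $\eta_x\times\eta_x$. The integrand is the probability that $\lambda^{-1}y$ and $\lambda^{-1}y'$ lie in the same $C_{\bi,j}$.

The pairs with $d(y,y')\le e^{-t}$ have measure at most $e^{-\delta t}$, by the definition of $\Omega_t$. For the other pairs we have $d(\lambda^{-1}y,\lambda^{-1}y')\ge K^{-n}e^{-t}$, and (5.1.3) applies. Thus, by the choice of $\beta$ and $\gamma$,
\[
\E\,Q_\bi(x)\le e^{-\delta t}+\rho^mK^{\alpha n}e^{\alpha t}=O(K^{2n_0}e^{-\gamma\kappa n_0}).\tag{5.1.6}
\]
By Jensen's inequality,
\[
\E|J_{\bi,\zeta}|=O\big(\|\zeta\|\,D^{1/2}K^{n_0/2}e^{-\gamma\kappa n_0/4}\big).
\]
We sum over $\zeta$ and average over $\bs$. Since $\sum\|\zeta\|\le K^{2n_0}$ and $D\le C^{2n_0}\pi(6\kappa n_0)$, (5.1.2) gives
\[
|J'|=O\big(\pi(6\kappa n_0)^{1/2}(K^3Ce^{-\gamma\kappa/4})^{n_0}\big)=O\big(\pi(6\kappa n_0)^{1/2}e^{-cn_0}\big).
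\]
With (5.1.5), this shows that $|J|=O(e^{-cn_0/2})$. For large $n_0$ this contradicts (5.1.4). \QED

\para{5.2. Remark.} No control is needed on the size of the supports of the approximants in Step 3. That size enters only through the polynomial $\pi$, which is the last datum to be fixed before $n_0\to\infty$. This is why no integrability assumption appears in the theorem.

\head{6. The class $\LE$ and its Betti numbers.}

\para{6.1. Definitions.} Let $A$ be a Cartan subalgebra of a separable II$_1$ factor $M$. For $t>0$, let $A^t\subset M^t$ denote the amplified inclusion [Po06a, 1.4.3].

We call $A$ \emph{linear} if some $A^t\subset M^t$ is isomorphic to $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$, for a free ergodic pmp action of a group $\Gamma\in\LL$.

We call $A$ \emph{expanding} if some $M^t$ has an expanding subalgebra $B_0$ with $B_0'\cap M^t=A^t$.

We denote by $\LE$ the class of factors having a Cartan subalgebra that is both linear and expanding.

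\begin{claim}{6.2. Theorem.}
Let $A$ and $B$ be Cartan subalgebras of a separable type ${\rm II}_1$ factor $M$. If $A$ is linear and $B$ is expanding, then $uBu^*=A$ for some unitary $u\in M$.
\end{claim}

\pf Unitary conjugacy of Cartan subalgebras is not affected by amplification. So we may assume $B=B_0'\cap M$, with $B_0\subset M$ expanding. The class $\LL$ is closed under products with finite groups. After replacing $\Gamma\curvearrowright X$ by $\Gamma\times\Z/d\Z\curvearrowright X\times\Z/d\Z$ for a suitable $d$, we may write $M=pNp$ and $A=L^\infty(X)p$. Here $N=L^\infty(X)\rtimes\Gamma$ and $p\in L^\infty(X)$. By Theorems 2.3 and 5.1, $B_0\prec_NL^\infty(X)$. We conclude by 1.2. \QED

Thus, in a factor $M\in\LE$, all linear Cartan subalgebras and all expanding ones belong to a single unitary conjugacy class. We denote by $\mathcal R_M$ the corresponding equivalence relation [FM77]. We put $\beta_k(M)=\beta_k(\mathcal R_M)$, where the right side is the $k$-th $\ell^2$-Betti number defined in [G02].

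\begin{claim}{6.3. Corollary.}
$1^\circ$. The class $\LE$ is closed under amplifications and tensor products.

$2^\circ$. If $M\in\LE$, then $\mathcal F(M)=\mathcal F(\mathcal R_M)$. Every automorphism of $M$ preserves the linear Cartan subalgebra, after an inner perturbation.

$3^\circ$. The numbers $\beta_k(M)$ are isomorphism invariants of $M\in\LE$. They satisfy
\[
\beta_k(M^t)=\beta_k(M)/t,\qquad\beta_k(M_1\overline\otimes M_2)=\sum_{i+j=k}\beta_i(M_1)\beta_j(M_2).
\]

$4^\circ$. Let $\Lambda\in\LL$, and let $\Lambda\curvearrowright Z$ be a free ergodic pmp action with a free expanding quotient. Then $M=L^\infty(Z)\rtimes\Lambda$ is in $\LE$, and $\beta_k(M)$ is the $k$-th $\ell^2$-Betti number of $\Lambda$.
\end{claim}

\pf Part $1^\circ$ follows from 3.2.3$^\circ$ and the fact that $\LL$ is closed under products. A linear Cartan inclusion has trivial $2$-cocycle, so it is determined by its equivalence relation [FM77]. Part $2^\circ$ is then a consequence of Theorem 6.2. Parts $3^\circ$ and $4^\circ$ follow from 3.1, Theorem 6.2, and the corresponding properties of equivalence relations in [G02]. \QED

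\para{6.4. Examples.} $1^\circ$. For $\Lambda\subset SL(d,\Z)$ as in 3.2.1$^\circ$, the factor $L(\Z^d\rtimes\Lambda)=L^\infty(\T^d)\rtimes\Lambda$ is in $\LE$. This includes all Zariski dense subgroups of $SL(d,\Z)$, of finite or infinite index.

$2^\circ$. The factor $L(\Z^{2n}\rtimes Sp(2n,\Z))$ is in $\LE$, and it has property (T) for $n\geq2$. By [B85] and [G02], its Betti numbers vanish except in degree $n(n+1)/2$, where the Betti number is positive and finite. So its tensor powers have trivial fundamental group and are pairwise not stably isomorphic.

$3^\circ$. Let $\Lambda\subset H$ and $\Delta$ be as in 3.2.2$^\circ$, and let $\Lambda\curvearrowright Z_0$ be any ergodic pmp action. The diagonal action on $Z=Z_0\times H/\Delta$ is free and ergodic, and $L^\infty(Z)\rtimes\Lambda\in\LE$.

\begin{claim}{6.5. Corollary.}
Let $\Lambda$ be a lattice in a connected simple linear Lie group $H$ of real rank at least $2$. Let $\Lambda\curvearrowright Z$ be a free ergodic pmp action with a free expanding quotient, and put $M=L^\infty(Z)\rtimes\Lambda$.

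$1^\circ$. $\mathcal F(M)=\{1\}$.

$2^\circ$. Assume $M^t\simeq L^\infty(X)\rtimes\Gamma$, for some $t>0$ and some free ergodic pmp action of a group $\Gamma\in\LL$. Then the two actions are stably orbit equivalent. Up to finite index and finite kernels, $\Gamma$ is a lattice in a group locally isomorphic to $H$.
\end{claim}

\pf The center $\Lambda_0$ of $\Lambda$ is finite, and $\mathcal R_M$ is stably isomorphic to the orbit relation of $\Lambda/\Lambda_0\curvearrowright Z/\Lambda_0$. Free ergodic pmp actions of lattices in centerless simple Lie groups of higher rank have orbit relations with trivial fundamental group. This is a consequence of Zimmer's cocycle superrigidity [Zi84], proved in [GG88]. So $1^\circ$ follows from 6.3.2$^\circ$.

In $2^\circ$, stable orbit equivalence follows from Theorem 6.2. The last assertion is then Furman's measure equivalence rigidity theorem [Fu99a]. \QED

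\begin{claim}{6.6. Corollary.}
For $n\ge3$, let $M_n=L(\Z^n\rtimes SL(n,\Z))$.

$1^\circ$. $\mathcal F(M_n)=\{1\}$, and the factors $M_n$ are pairwise not stably isomorphic.

$2^\circ$. Every automorphism of $M_n$ is the product of an inner automorphism and an automorphism preserving $L(\Z^n)$.

$3^\circ$. Assume $M_n\simeq L^\infty(X)\rtimes\Gamma$, for a free ergodic pmp action of a group $\Gamma\in\LL$. Then $\Gamma\curvearrowright X$ is conjugate to $SL(n,\Z)\curvearrowright\T^n$, up to finite index subgroups and finite normal subgroups.
\end{claim}

\pf Parts $1^\circ$ and $2^\circ$ follow from 6.3, 6.4.1$^\circ$ and 6.5. In $3^\circ$ the two actions are orbit equivalent, by Theorem 6.2. By [Fu99b], the orbit relation of $SL(n,\Z)\curvearrowright\T^n$, $n\geq3$, determines the group and the action up to finite groups. \QED

\para{6.7. Remarks.} $1^\circ$. The condition on the amenable radical cannot be dropped. Consider the discrete linear group $\Gamma=\Z^2\rtimes SL(2,\Z)$, with its affine action on $\Z_\ell^2$ for a prime $\ell$. The crossed product has $L(\Z^2)$ as a second Cartan subalgebra, not conjugate to $L^\infty(\Z_\ell^2)$ [OP10b]. This second Cartan subalgebra is expanding.

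$2^\circ$. Neither can (3.1.3) be dropped from Theorem 5.1. The subalgebra $L(\Z^2)\subset L(SL(3,\Z))$ satisfies the other conditions in 3.1, and it does not intertwine into $L^\infty(X)$ in any crossed product $L^\infty(X)\rtimes SL(3,\Z)$. In the proof, (3.1.3) is used only in Step 2.

\para{6.8. Problem.} Is every Cartan subalgebra of $M_n$ unitarily conjugate to $L(\Z^n)$? By property (T), every Cartan subalgebra of $M_n$ is rigid. It would therefore be enough to prove Theorem 5.1 for rigid Cartan subalgebras in place of expanding ones. What is missing is an analogue of the exponential estimate (5.1.6).

\head{References}

\begin{small}
\begin{itemize}
\item[{[B85]}] A. Borel: \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 95--105.
\item[{[BFLM11]}] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes: \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.
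\item[{[BIP21]}] R. Boutonnet, A. Ioana, J. Peterson: \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 445--482.
\item[{[BQ16]}] Y. Benoist, J.-F. Quint: ``Random walks on reductive groups'', Springer, 2016.
\item[{[C80]}] A. Connes: \emph{A factor of type II$_1$ with countable fundamental group}, J. Operator Theory \textbf{4} (1980), 151--153.
\item[{[C94]}] A. Connes: ``Noncommutative geometry'', Academic Press, 1994.
\item[{[CDHK24]}] I. Chifan, S. Das, C. Houdayer, K. Khan: \emph{Examples of property (T) II$_1$ factors with trivial fundamental group}, Amer. J. Math. \textbf{146} (2024).
\item[{[CIOS23]}] I. Chifan, A. Ioana, D. Osin, B. Sun: \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. \textbf{198} (2023), 1261--1303.
\item[{[EM04]}] A. Eskin, G. Margulis: \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in ``Random walks and geometry'', de Gruyter, 2004, 431--444.
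\item[{[F63]}] H. Furstenberg: \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963), 377--428.
\item[{[Fe69]}] H. Federer: ``Geometric measure theory'', Springer, 1969.
\item[{[FM77]}] J. Feldman, C. C. Moore: \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--359.
\item[{[Fu99a]}] A. Furman: \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999), 1059--1081.
\item[{[Fu99b]}] A. Furman: \emph{Orbit equivalence rigidity}, Ann. of Math. \textbf{150} (1999), 1083--1108.
\item[{[G02]}] D. Gaboriau: \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002), 93--150.
\item[{[GG88]}] S. Gefter, V. Golodets: \emph{Fundamental groups for ergodic actions and actions with unit fundamental groups}, Publ. RIMS \textbf{24} (1988), 821--847.
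\item[{[Io18]}] A. Ioana: \emph{Rigidity for von Neumann algebras}, Proc. ICM 2018; arXiv:1712.00151.
\item[{[La00]}] V. Lafforgue: \emph{A proof of property (RD) for cocompact lattices of $SL(3,\R)$ and $SL(3,\mathbb C)$}, J. Lie Theory \textbf{10} (2000), 255--267.
\item[{[LdS11]}] V. Lafforgue, M. de la Salle: \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.
\item[{[OAI26a]}] OpenAI: \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, September 2026, github.com/openai/math.
\item[{[OAI26b]}] OpenAI: \emph{The arithmetic category and stable recovery of lattice factors}, preprint, September 2026, github.com/openai/math.
\item[{[OP10a]}] N. Ozawa, S. Popa: \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.
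\item[{[OP10b]}] N. Ozawa, S. Popa: \emph{On a class of II$_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. \textbf{132} (2010), 841--866.
\item[{[Po06a]}] S. Popa: \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006), 809--899.
\item[{[Po06b]}] S. Popa: \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. \textbf{165} (2006), 369--408.
\item[{[Po07]}] S. Popa: \emph{Deformation and rigidity for group actions and von Neumann algebras}, Proc. ICM 2006, Vol. I, 445--477.
\item[{[PV14a]}] S. Popa, S. Vaes: \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. \textbf{212} (2014), 141--198.
\item[{[PV14b]}] S. Popa, S. Vaes: \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.
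\item[{[Ra72]}] M. S. Raghunathan: ``Discrete subgroups of Lie groups'', Springer, 1972.
\item[{[Ti72]}] J. Tits: \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.
\item[{[Va08]}] S. Vaes: \emph{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 743--788.
\item[{[Vo96]}] D. Voiculescu: \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.
\item[{[Zh26]}] S. Zhou: \emph{ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.
\item[{[Zi84]}] R. Zimmer: ``Ergodic theory and semisimple groups'', Birkh\"auser, 1984.
\end{itemize}
\end{small}

\end{document}
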